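\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbf I}
\newcommand{\M}{\mathbf M}
\newcommand{\Ent}{\mathcal E}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\rstr}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Isoperimetric inequalities without cones]{Isoperimetric inequalities of
euclidean type without cone-type inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
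\maketitle

\section{Introduction}

This paper characterizes the complete quasiconvex metric spaces that admit
isoperimetric inequalities of euclidean type: all integral cycles can be filled
with the euclidean bound as soon as boundaries of simplices can. In particular,
the inequalities hold in every complete Lipschitz connected space, although such
a space need not admit cone-type inequalities. This extends theorems of Wenger
\cite{We05} and of Basso, Wenger and Young \cite{BWY}, and answers three
questions raised in \cite{BWY}.

\subsection{Statement of the main result}

Let $X$ be a complete metric space and $\I_k(X)$ the group of integral
$k$-currents of Ambrosio and Kirchheim \cite{AK}. For a cycle $T\in\I_k(X)$,
$k\geq1$, let $\Fill(T)$ be the infimum of the masses $\M(S)$ of all
$S\in\I_{k+1}(X)$ with $\partial S=T$. The space admits an \emph{isoperimetric
inequality of euclidean type}, respectively a \emph{cone-type inequality}, for
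$\I_k(X)$ if all such cycles satisfy
\[
 \Fill(T)\leq D\,\M(T)^{\frac{k+1}{k}},\qquad\text{respectively}\qquad
 \Fill(T)\leq C\diam(\spt T)\,\M(T).
\]
Building on Gromov's work on Riemannian manifolds \cite{Gr83}, Wenger \cite{We05}
proved that the cone-type inequality for $\I_k(X)$ implies the euclidean one,
provided that $k=1$ or that the euclidean one holds for $\I_{k-1}(X)$.

A cone-type inequality is itself a statement about all cycles. It is natural to
ask for a hypothesis that involves only the simplest ones. Recall that $X$ is
\emph{Lipschitz $k$-connected} with constant $c$ if, for $0\leq m\leq k$, every
$\delta$-Lipschitz map $S^m\to X$ has a $c\delta$-Lipschitz extension to the unit
ball. For $k=0$ this is \emph{quasiconvexity}. Extending work of Young
\cite{Yo14}, Basso, Wenger and Young \cite{BWY} proved two implications for
quasiconvex spaces of finite Nagata dimension: Lipschitz $k$-connectedness
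implies the euclidean inequalities up to dimension $k$, and these imply the
cone-type inequalities. Their constants depend on the Nagata dimension. They
left open whether either implication holds in general, and whether the euclidean
inequalities pass to products and ultralimits.

Let $C_m(X)$ be the free abelian group on the tuples $a=(x_0,\dots,x_m)$ of
points of $X$, with boundary
$\partial a=\sum_i(-1)^i(x_0,\dots,\widehat{x_i},\dots,x_m)$.

\begin{defn}\label{def:simplices}
The space $X$ admits simplices up to dimension $n$, with constant $A$, if there
are homomorphisms $\sigma\colon C_m(X)\to\I_m(X)$, $0\leq m\leq n$, which commute
with $\partial$ and satisfy $\sigma(x)=\cur{x}$ for $x\in X$ and
\[
 \M(\sigma(a))\leq A(\diam a)^m\qquad\text{for }a=(x_0,\dots,x_m),\quad
 1\leq m\leq n.
\]
\end{defn}

No continuity in $a$ and no control of the supports is required. Our main result
is the following.

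\begin{thm}\label{thm:main}
For a complete metric space $X$ and $k\geq1$ the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ admits simplices up to dimension $k+1$.
\item[(ii)] $X$ is quasiconvex and admits isoperimetric inequalities of euclidean
type for $\I_1(X),\dots,\I_k(X)$.
\end{enumerate}
The constants in either statement depend only on $k$ and those in the other.
\end{thm}

\begin{cor}\label{cor:LC}
Every complete metric space which is Lipschitz $k$-connected with constant $c$
admits an isoperimetric inequality of euclidean type for $\I_k$, with a constant
depending only on $k$ and $c$.
\end{cor}

\begin{cor}\label{cor:stable}
Property {\rm(ii)} passes to finite products, and to ultralimits of complete
spaces which have it with uniform constants. In particular it passes to
asymptotic cones.
\end{cor}

Quasiconvexity cannot be omitted for limits, since finite sets converge to a
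circle. For fillings of curves by discs, stability under ultralimits is treated
in \cite{LWY,SW}.

The proof of Theorem~\ref{thm:main} passes through a weakening of the cone-type
inequality. For a compact set $K$, let $N(K,s)$ be the least number of closed
balls of radius $s$ with centers in $K$ that cover $K$. In analogy with Dudley's
integral \cite{Du}, put
\[
 \Ent_k(K):=\int_0^{\diam K}\log^k\bigl(1+2N(K,s)\bigr)\,ds .
\]
We say that $X$ admits an \emph{entropy inequality} for $\I_k(X)$ if
\begin{equation}\label{eq:entropy}
 \Fill(T)\leq E\,\Ent_k(\spt T)\,\M(T)
\end{equation}
for all nonzero cycles $T\in\I_k(X)$ with compact support and
$\Ent_k(\spt T)<\infty$.

\begin{thm}\label{thm:step}
Let $X$ be complete and admit an entropy inequality for $\I_k(X)$. If $k\geq2$,
assume also the euclidean inequality for $\I_{k-1}(X)$. Then $X$ admits the
euclidean inequality for $\I_k(X)$, with a constant depending only on $k$ and the
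constants in the hypotheses.
\end{thm}

Since $\Ent_k(K)\geq\diam K$, this contains the main theorem of \cite{We05}. Our
last theorem shows that the gain in generality is strict, and determines by how
much the cone-type inequality can fail.

\begin{thm}\label{thm:log}
{\rm(a)} Let $X$ be complete and admit simplices up to dimension $k+1$ with
constant $A$. If $R>0$ and $T\in\I_k(X)$ is a cycle with $\diam(\spt T)\leq R$,
then
\[
 \Fill(T)\leq C(k,A)\,R\,\M(T)\log^k\bigl(e+R^{-k}\M(T)\bigr).
\]
{\rm(b)} There is a compact metric space $X$, Lipschitz $m$-connected for every
$m$, with the following property. For every $k\geq2$ there are $c_k>0$ and cycles
$T_n\in\I_k(X)$ such that, with $R_n:=\diam(\spt T_n)$, we have
$R_n^{-k}\M(T_n)\to\infty$ and
\[
 \Fill(T_n)\geq c_k\,R_n\,\M(T_n)\log^k\bigl(e+R_n^{-k}\M(T_n)\bigr).
\]
\end{thm}

The space in (b) thus admits the euclidean inequality in every dimension, and the
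cone-type inequality in no dimension $k\geq2$. Neither \cite{We05} nor \cite{BWY}
applies to it. Since the $T_n$ can be coned off in any Banach space containing
$X$, it also shows that the undistortedness theorem \cite[Theorem 1.1]{BWY} fails
without the assumption on the Nagata dimension.

We do not optimize multiplicative constants. For $\mathrm{CAT}(0)$ spaces, where
cones are available, the sharp constant is the subject of \cite{OA,Ly}, and
better exponents at and above the asymptotic rank are studied in
\cite{DLPS,LSU,Pe,St}. Fillings of Lipschitz spheres are the subject of the
recent preprint \cite{VW}, whose text was not available to us.

\subsection{Outline of the main argument}

The principal step, Proposition~\ref{prop:entropy}, derives \eqref{eq:entropy}
from the existence of simplices. We approximate a cycle $T$ by simplicial cycles
at the scales $s=4^{-j}\diam(\spt T)$ and join consecutive approximations by
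simplicial chains. Fillings of this telescoping kind appear in \cite{Yo13,LSU}.
They rest on the deformation theorem, whose constants depend on the dimension of
an ambient complex.

We replace the deformation theorem by repeated slicing. Balls around the $N$
points of an $s$-net are removed one at a time, from $T$ and from all slices
created earlier. The radii are chosen by the region growing method from the
theory of multicommodity flows \cite{LR,GVY}, applied to a single measure which
accounts for the pieces of all dimensions. Each drop in dimension then costs a
factor of order $s^{-1}\log N$. The incidences between the pieces are recorded in
a double complex of \v{C}ech--de Rham type, and the $0$-dimensional pieces yield
about $s^{-k}\M(T)\log^kN$ simplices of dimension $k+1$. Their total mass is of
order $s\,\M(T)\log^kN$, and summing over the scales gives \eqref{eq:entropy}.

If $T$ has a lower density bound, then $N$ is polynomial in $1/s$ and the sum
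converges. Theorem~\ref{thm:step} is proved by reduction to this case, using a
variant of the decompositions in \cite{Gr83,We05,We11}.

The example in Theorem~\ref{thm:log} is built from hyperbolic manifolds whose
injectivity radius is logarithmic in the volume. Stadler \cite{St} used such
surfaces to produce a logarithmic loss in a different filling problem. Our lower
bound comes from the bounded volume cocycle of Gromov and Thurston \cite{Gr82}.

\medskip

Section~\ref{sec:currents} collects facts on currents and constructs simplices in
various spaces. Theorems~\ref{thm:main} and~\ref{thm:step} and the corollaries
are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:log} in
Section~\ref{sec:log}.

\section{Currents in metric spaces and simplex constructions}\label{sec:currents}

\subsection{Definitions and theorems}

We follow the notation and conventions of \cite{AK,We05}. Balls $B(x,r)$ are
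closed, $\|F\|$ is the mass measure of $F$, and weak convergence means pointwise
convergence of functionals. An element $F\in\I_0(X)$ is a finite integer
combination of points, so $F(1)$ is an integer with $|F(1)|\leq\M(F)$. We define
its boundary and its slices to be zero. We write $\lesssim$ for an inequality up
to a factor depending only on the dimensions of the currents and the constants in
the hypotheses. The following facts will be used.

\smallskip
\noindent\emph{Slicing} \cite[Theorems 5.6, 5.7]{AK}. Let $F\in\I_m(X)$ and let
$u$ be $1$-Lipschitz. For almost every $r$ the currents $F\rstr\{u\leq r\}$ and
\[
 \langle F,u,r\rangle:=\partial(F\rstr\{u\leq r\})-(\partial F)\rstr\{u\leq r\}
\]
are integral, the latter is supported in $\spt F\cap\{u=r\}$, and
$\M(\langle F,u,r\rangle)\leq\frac{d}{dr}\|F\|(\{u\leq r\})$.

\smallskip
\noindent\emph{Summation.} Integer rectifiable currents are complete with respect
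to mass. Hence, if $S_i\in\I_{k+1}(X)$ and the boundaries of the partial sums of
$\sum S_i$ converge weakly to $T\in\I_k(X)$, then $\Fill(T)\leq\sum\M(S_i)$.

\smallskip
\noindent\emph{The ambient Banach space.} We embed $X$ isometrically in
$Y:=\ell^\infty(X)$. By \cite{We05}, $Y$ admits the euclidean inequality for
$\I_m(Y)$ with a constant depending only on $m$. Currents in $X$ which bound
currents in $Y$ of mass tending to $0$ converge weakly to $0$. For $x\in Y$ and
$F\in\I_m(Y)$ with bounded support, let $x\Join F\in\I_{m+1}(Y)$ be the straight
cone, see \cite[Section 10]{AK} and \cite[Section 2]{We05}. It is additive in
$F$, and
\begin{equation}\label{eq:cone}
 \partial(x\Join F)=
 \begin{cases}F-x\Join\partial F,&m\geq1,\\ F-F(1)\cur{x},&m=0.\end{cases}
\end{equation}
If a ball of radius $r$ contains $x$ and $\spt F$, then it contains
$\spt(x\Join F)$, and $\M(x\Join F)\lesssim r\,\M(F)$.

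\smallskip
\noindent\emph{Ekeland's principle.} Let $\Phi\geq0$ be continuous on a complete
metric space, $z_0$ a point and $\varepsilon>0$. There is a point $z$ with
$\Phi(z)\leq\Phi(z_0)$ and $\Phi(z)\leq\Phi(z')+\varepsilon d(z,z')$ for all
$z'$.

\smallskip
The next density estimate is of a standard kind, compare \cite{We05,We11}.

\begin{lem}\label{lem:density}
Let $k\geq1$. If $k\geq2$, assume the euclidean inequality for $\I_{k-1}(X)$ with
constant $D'$. Let $F\in\I_k(X)$ and $\rho\in(0,\infty]$ satisfy
\begin{equation}\label{eq:quasimin}
 \M(F)\leq\M(F-U)+\tfrac12\M(U)\quad\text{for all cycles $U\in\I_k(X)$ with }
 \M(U)\leq\rho^k.
\end{equation}
Then, with $c=c(k,D')>0$, we have $\|F\|(B(x,r))\geq cr^k$ whenever $x\in\spt F$
and $0<r\leq\min\{\rho,d(x,\spt\partial F)\}$. If $F$ is a cycle, then $\spt F$
is compact and every closed $K\subset\spt F$ satisfies
\begin{equation}\label{eq:cover}
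 N(K,s)\leq 2^kc^{-1}\M(F)\min\{s,\rho\}^{-k}.
\end{equation}
\end{lem}

\begin{proof}
Put $\beta(t):=\|F\|(B(x,t))$, which is positive for $t>0$. Taking
$c\leq\frac12$, we may assume $\beta(r)<\rho^k/2$. For almost every $t<r$ the
current $\partial(F\rstr B(x,t))$ is integral and has mass at most $\beta'(t)$.
It has no filling $W$ with $\M(W)<\beta(t)/3$, because $U=F\rstr B(x,t)-W$ would
violate \eqref{eq:quasimin}. If $k=1$ it is therefore nonzero, and
$\beta'(t)\geq1$. If $k\geq2$ we get $\beta(t)\leq3D'\beta'(t)^{k/(k-1)}$. In both
cases $(\beta^{1/k})'$ has a positive lower bound almost everywhere on $(0,r)$,
and integration gives the first claim. For \eqref{eq:cover}, take a maximal
subset of $K$ with mutual distances $>s$ and use the disjoint balls of radius
$\frac12\min\{s,\rho\}$ around its points. In particular, the closed set $\spt F$
is totally bounded.
\end{proof}

\subsection{Spaces admitting simplices}

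\begin{prop}\label{prop:LC}
A complete Lipschitz $k$-connected space admits simplices up to dimension $k+1$,
with a constant depending only on $k$ and the connectivity constant.
\end{prop}

\begin{proof}
By induction on $m\leq k+1$ we choose, for every $a=(x_0,\dots,x_m)$, a map $f_a$
from the standard simplex $\Delta^m$ to $X$ with $\Lip(f_a)\lesssim\diam a$, whose
restriction to the $i$-th facet is the map chosen for the $i$-th face of $a$. For
$m=0$ its value is $x_0$. For $m\geq1$ the maps already chosen fit together to a
map on $\partial\Delta^m$ with Lipschitz constant $\lesssim\diam a$, which extends
by hypothesis. Put $\sigma(a):=f_{a\#}\cur{\Delta^m}$.
\end{proof}

Given $\sigma$, let $K(a)$ be the union of the sets $\spt\sigma(a')$ over all
nonempty subtuples $a'$ of $a$.

\begin{prop}\label{prop:converse}
A complete space with property {\rm(ii)} of Theorem~\ref{thm:main} admits
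simplices up to dimension $k+1$ such that each $K(a)$ is compact,
$\diam K(a)\lesssim\diam a$, and $N(K(a),\varepsilon\diam a)\leq N_*(\varepsilon)$
for all $\varepsilon>0$. The constant $A$ and the function $N_*$ depend only on
$k$ and the constants in {\rm(ii)}.
\end{prop}

\begin{proof}
Let $\sigma(x,y)$ be induced by a curve from $x$ to $y$ of length
$\lesssim d(x,y)$. Let $2\leq m\leq k+1$ and $a=(x_0,\dots,x_m)$, and suppose that
$\sigma$ has been constructed below dimension $m$. The cycle $\sigma(\partial a)$
has mass $\lesssim(\diam a)^{m-1}$, hence a filling of mass
$\lesssim(\diam a)^m$. Ekeland's principle, applied to the mass on the set of all
fillings, gives such a filling $\sigma(a)$ which satisfies \eqref{eq:quasimin} in
dimension $m$ with $\rho=\infty$.

Let $K'$ be the union of the sets $K(a')$ over the proper subtuples $a'$. It
contains $\spt\partial\sigma(a)$. By Lemma~\ref{lem:density}, every
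$x\in\spt\sigma(a)$ satisfies $d(x,K')\lesssim\diam a$. By the same lemma, a
subset of $\spt\sigma(a)$ whose points have distance $>\varepsilon\diam a$ from
each other and from $K'$ has $\lesssim\varepsilon^{-m}$ elements. The claims on
$K(a)$ follow by induction.
\end{proof}

\begin{prop}\label{prop:stable}
The product of two complete spaces with property {\rm(ii)} admits simplices up to
dimension $k+1$. So does every ultralimit of complete pointed spaces which have
{\rm(ii)} with uniform constants.
\end{prop}

\begin{proof}
We use the simplices of Proposition~\ref{prop:converse}. Call a function
\emph{elementary} if it is a bounded Lipschitz function of finitely many distance
functions $d(y_i,\cdot)$. On a compact set with dense sequence $(y_i)$, a
Lipschitz function $f$ is the uniform limit of the functions
$\min_{i\leq l}\{f(y_i)+\Lip(f)d(y_i,\cdot)\}$, which are elementary after
truncation. By the continuity axiom, identities between compactly supported
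currents and their boundaries may therefore be tested on tuples of elementary
functions.

\emph{Products.} Let $F\in\I_m(X)$ and $F'\in\I_n(X')$ have compact support. By
\cite[Theorem 4.5]{AK}, \cite[Lemma 4]{Ki} and John's theorem,
$F=\sum_i\varphi_{i\#}\cur{\theta_i}$, where the $\varphi_i$ are bi-Lipschitz maps
on compact subsets of $\R^m$, with constants depending only on $m$, and the
$\theta_i$ are integer valued with $\sum\|\theta_i\|_{L^1}\lesssim\M(F)$. Represent
$F'$ in the same way and put
\[
 F\times F':=\sum_{i,j}(\varphi_i\times\varphi'_j)_\#\cur{\theta_i\otimes\theta'_j}.
\]
This current is integer rectifiable, of mass $\lesssim\M(F)\M(F')$. For Lipschitz
maps $g\colon X\to\R^l$ and $g'\colon X'\to\R^l$, Fubini's theorem shows that
$(g\times g')_\#(F\times F')$ is the classical product of $g_\#F$ and $g'_\#F'$.
Every tuple of elementary functions on $X\times X'$ factors through such a map
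$g\times g'$. It follows from \cite[4.1.8]{Fe} that $F\times F'$ is independent of
the choices, is biadditive, and has boundary
$\partial F\times F'+(-1)^mF\times\partial F'$. In particular it is integral. The
Alexander--Whitney formula
\[
 \bigl((x_0,x_0'),\dots,(x_m,x_m')\bigr)\longmapsto
 \sum_{i=0}^m\sigma(x_0,\dots,x_i)\times\sigma'(x'_i,\dots,x'_m)
\]
now defines a chain map with the required mass bound.

\emph{Ultralimits.} Let $X_\omega=\lim_\omega(X_n,o_n)$, and fix a representing
sequence for each point of $X_\omega$. A tuple $a=(x_0,\dots,x_m)$ in $X_\omega$
then determines tuples $a^n$ in $X_n$. The sets $K(a^n)$ are uniformly bounded and
uniformly compact, so by \cite{Gr81} they admit isometric embeddings $\iota_n$
into one compact space $Z$. The currents $\iota_{n\#}\sigma_n(a^n)$ lie in a set
$\{F\in\I_m(Z):\M(F)+\M(\partial F)\leq C\}$. This set is compact and metrizable in
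the weak topology \cite[Proposition 5.1, Theorems 5.2, 8.5]{AK}, so they have an
$\omega$-limit $F$. It has mass at most $A(\diam a)^m$ and is supported in
$\{\lim_\omega\iota_n(y_n):y_n\in K(a^n)\}$, which embeds isometrically in
$X_\omega$ by $\lim_\omega\iota_n(y_n)\mapsto[(y_n)]$. Let $\sigma(a)$ be the
image of $F$.

Let $\pi^n$ be tuples of uniformly bounded and uniformly Lipschitz functions on
$X_n$, with ultralimit $\pi$. Extend $\pi^n\circ\iota_n^{-1}$ to $Z$ with the same
bounds. The extensions converge uniformly along $\omega$, so the equicontinuity
estimate \cite[Proposition 5.1]{AK} gives
\[
 \sigma(a)(\pi)=\lim\nolimits_\omega\sigma_n(a^n)(\pi^n).
\]
Every tuple of elementary functions on $X_\omega$ is such a $\pi$. Hence
$\partial\sigma(a)=\sigma(\partial a)$.
\end{proof}

\section{Multiscale decomposition and proof of the main result}\label{sec:main}

Most of this section is devoted to the following proposition.

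\begin{prop}\label{prop:entropy}
If a complete space $X$ admits simplices up to dimension $k+1$ with constant $A$,
then it admits the entropy inequality \eqref{eq:entropy} for $\I_k(X)$ with
$E=256\cdot32^kA$.
\end{prop}

Fix a nonzero cycle $T\in\I_k(X)$ with compact support $K$. For $j\geq0$ put
\[
 s_j:=4^{-j}\diam K,\qquad N_j:=N(K,s_j),\qquad
 \lambda_j:=\frac{2\log(1+2N_j)}{s_j}.
\]
Then $N_0=1$, $\lambda_{j+1}\geq4\lambda_j$ and $\lambda_js_j\geq1$. Let
$P_j\subset K$ consist of the centers of $N_j$ balls of radius $s_j$ covering $K$.
We tag each element of $P_j$ with its \emph{generation} $j$, so that the $P_j$
become disjoint sets of \emph{letters}. A \emph{word} $a$ is a finite tuple of
letters, and $|a|$ is its length. The empty word is allowed, with
$\partial(x)=\emptyset$ and $\partial\emptyset=0$.

A \emph{labelled chain} of degree $n$ is a finite sum
\[
 Z=\sum_a a\otimes Z_a,\qquad Z_a\in\I_{n+1-|a|}(X),\quad\spt Z_a\subset K.
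\]
A word $a$ \emph{occurs} in $Z$ if $Z_a\neq0$. Restriction to a set acts on the
coefficients. We define two additive operators, the second for each letter $p$, by
\[
 \db(a\otimes F):=\partial a\otimes F+(-1)^{|a|}a\otimes\partial F,\qquad
 p*(a\otimes F):=(p,a)\otimes F.
\]
Then
\begin{equation}\label{eq:homotopy}
 \db\db Z=0,\qquad\db(p*Z)=Z-p*\db Z.
\end{equation}
We measure labelled chains by
\[
 |Z|_\lambda:=\sum_a\lambda^{\dim Z_a}\M(Z_a),\qquad
 \tau(Z):=\sum_{|a|=1}\M(Z_a).
\]
If $n\geq0$, the $0$-dimensional coefficients define a chain
\[
 \kappa(Z):=\sum_{|a|=n+1}Z_a(1)\,a\in C_n(X).
\]
The absolute values of its coefficients sum to at most $|Z|_\lambda$, for every
$\lambda>0$. Since $(\partial F)(1)=0$ for $F\in\I_1(X)$, we have
$\kappa(\db Z)=\partial\kappa(Z)$ if $n\geq1$.

Call $Z$ \emph{local} if $\spt Z_a\subset B(x,2s_l)$ whenever $x\in P_l$ is a
letter of $a$. A \emph{resolution of generation $j$} is a local labelled chain
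$Z$ of degree $k$ with $\db Z=\emptyset\otimes T$ in which only nonempty words
with letters in $P_j$ occur. The first lemma passes from one generation to the
next.

\begin{lem}\label{lem:refine}
Let $Z$ be a resolution of generation $j$ and $\lambda:=\lambda_{j+1}$. There are
a resolution $Z'$ of generation $j+1$ and a labelled chain $H$ of degree $k+1$
such that
\begin{enumerate}
\item[(i)] $Z-Z'=\db H$;
\item[(ii)] $|Z'|_\lambda\leq3|Z|_\lambda$, $|H|_\lambda\leq3|Z|_\lambda$ and
$\tau(Z')\leq\tau(Z)$;
\item[(iii)] every word occurring in $H$ has diameter at most $4s_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $s=s_{j+1}$, $P_{j+1}=\{p_1,\dots,p_N\}$, $u_i=d(p_i,\cdot)$,
$|\cdot|=|\cdot|_\lambda$ and $\mu=|Z|>0$. Call a word \emph{active} if it contains
a letter of $P_j$, and \emph{settled} otherwise. A labelled chain is active or
settled if all words occurring in it are.

Starting from $U_0:=Z$, we define active chains $U_1,\dots,U_N$ of degree $k$.
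Given $U_{i-1}$ and a radius $r_i\in(s,2s)$ to be chosen, put $B_i:=B(p_i,r_i)$
and
\begin{gather*}
 W_i:=U_{i-1}\rstr B_i,\qquad
 \Sigma_i:=\sum_a(-1)^{|a|}a\otimes\langle(U_{i-1})_a,u_i,r_i\rangle,\\
 U_i:=U_{i-1}-W_i+p_i*\Sigma_i .
\end{gather*}

\emph{Choice of the radii.} Assume that $|U_{i-1}|\leq2\mu$. The function
\[
 \beta(r):=\frac{\mu}{N}+\sum_a\lambda^{\dim(U_{i-1})_a}\|(U_{i-1})_a\|(B(p_i,r))
\]
is non-decreasing, with values in $[\mu/N,(1+2N)\mu/N]$. Hence
\[
 \int_s^{2s}\frac{\beta'(r)}{\beta(r)}\,dr\leq\log(1+2N)=\frac{\lambda s}{2},
\]
and $\beta'\leq\lambda\beta/2$ on a subset of $(s,2s)$ of positive measure. Choose
$r_i$ in this subset so that the slicing theorem applies to each of the finitely
many coefficients of $U_{i-1}$. Since slicing lowers the dimension by one,
\[
 |\Sigma_i|\leq\lambda^{-1}\beta'(r_i)\leq\tfrac12\bigl(|W_i|+\mu/N\bigr).
\]
As $|U_{i-1}-W_i|=|U_{i-1}|-|W_i|$, this yields
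$|U_i|\leq|U_{i-1}|-\frac12|W_i|+\frac{\mu}{2N}$. By induction
$|U_i|\leq\frac32\mu$ for all $i$, so the construction can be continued. Summing
over $i$ gives
\begin{equation}\label{eq:W}
 \sum_{i=1}^N|W_i|\leq3\mu .
\end{equation}
The coefficients of $U_i$ are supported in
$K\cap\bigcap_{l\leq i}\{u_l\geq r_l\}$. Since $r_l>s$ and the balls $B(p_l,s)$
cover $K$, we have $U_N=0$.

\emph{The chains $Z'$ and $H$.} By the definition of slices,
\begin{equation}\label{eq:dW}
 \db W_i=(\db U_{i-1})\rstr B_i+\Sigma_i .
\end{equation}
Put $V_i:=p_i*\bigl((\db U_{i-1})\rstr B_i\bigr)$. Then \eqref{eq:homotopy} gives
\begin{equation}\label{eq:telescope}
 \db(p_i*W_i)=W_i-V_i-p_i*\Sigma_i=U_{i-1}-U_i-V_i .
\end{equation}
So $Z':=\sum V_i$ and $H:=\sum p_i*W_i$ satisfy (i), and
$\db Z'=\db Z=\emptyset\otimes T$. Applying $\db$ to \eqref{eq:telescope} gives
$\db U_i=\db U_{i-1}-\db V_i$. Since $\db U_0=\emptyset\otimes T$ is settled, it
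follows by induction that all $V_i$ and all $\db U_i$ are settled. Thus only
nonempty words with letters in $P_{j+1}$ occur in $Z'$.

Locality is preserved by sums, restrictions, slices and $\db$. It is preserved by
$p_i*$ on chains whose coefficients are supported in $B_i$. So all the chains
constructed are local. Hence $Z'$ is a resolution of generation $j+1$, and (iii)
holds because all letters of a word $a$ occurring in $H$ lie within $2s_j$ of any
point of $\spt H_a$.

\emph{The estimates.} The bound for $H$ follows from \eqref{eq:W}. The chains $W_i$
and $\Sigma_i$ are active. By \eqref{eq:dW}, the settled chain
$(\db U_{i-1})\rstr B_i$ is therefore obtained from
$\sum_a\partial a\otimes(W_i)_a$ by discarding the active words. An active word
has at most one settled face. Hence $|V_i|\leq|W_i|$ and
$\tau(V_i)\leq\tau(W_i)$, and \eqref{eq:W} gives $|Z'|\leq3\mu$. Finally, no word of
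length one occurs in $p_i*\Sigma_i$. Thus $\tau(W_i)=\tau(U_{i-1})-\tau(U_i)$, and
$\tau(Z')\leq\tau(Z)$.
\end{proof}

The second lemma shows that the simplicial cycle of a resolution approximates
$T$. Cones enter only here, and they are taken in $Y$.

\begin{lem}\label{lem:approx}
Let $\sigma$ be as in Definition~\ref{def:simplices}, with $n\geq k$, and let $Z$
be a resolution of generation $j$. Then $T-(-1)^k\sigma(\kappa(Z))$ bounds an
element of $\I_{k+1}(Y)$ of mass $\lesssim s_j^{k+1}|Z|_{\lambda_j}$.
\end{lem}

\begin{proof}
Put $z:=\kappa(Z)$. Then $\partial z=\kappa(\emptyset\otimes T)=0$. Define affine
simplices $\alpha$ and iterated cones $J$ in $Y$ by
\begin{align*}
 \alpha(x)&:=\cur{x},&\alpha(p,a)&:=p\Join\alpha(a),\\
 J(\emptyset\otimes F)&:=F,&J((p,a)\otimes F)&:=p\Join J(a\otimes F).
\end{align*}
By \eqref{eq:cone} and induction on $|a|\geq1$, the map $\alpha$ commutes with
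$\partial$ and
\[
 \partial J(a\otimes F)=J\db(a\otimes F)+
 \begin{cases}(-1)^{|a|}F(1)\,\alpha(a),&\dim F=0,\\0,&\dim F\geq1.\end{cases}
\]
Therefore $\partial JZ=T-(-1)^k\alpha(z)$. If $a$ occurs in $Z$, then its letters
and $\spt Z_a$ lie in a ball of radius $4s_j$. Since $|a|=k+1-\dim Z_a$ and
$\lambda_js_j\geq1$, we get
\[
 \M(JZ)\lesssim\sum_as_j^{|a|}\M(Z_a)\leq s_j^{k+1}|Z|_{\lambda_j}.
\]

Next we construct homomorphisms $G\colon C_m(X)\to\I_{m+1}(Y)$, $0\leq m\leq k$,
with $\partial G+G\partial=\sigma-\alpha$ and $\M(G(a))\lesssim(\diam a)^{m+1}$.
Put $G=0$ for $m=0$. For $m\geq1$ the current
$\sigma(a)-\alpha(a)-G(\partial a)$ is, by induction, an $m$-cycle of mass
$\lesssim(\diam a)^m$. Let $G(a)$ be a filling given by the euclidean inequality
in $Y$. Then $\partial G(z)=\sigma(z)-\alpha(z)$ and
$\M(G(z))\lesssim s_j^{k+1}|Z|_{\lambda_j}$. The current $JZ-(-1)^kG(z)$ is as
required.
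\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Let $T$ be as above with $\Ent_k(K)<\infty$, and put $M:=\M(T)$. If $P_0=\{o\}$,
then $Z^0:=(o)\otimes T$ is a resolution of generation $0$.
Lemma~\ref{lem:refine} yields resolutions $Z^j$ and chains $H^j$ with
$Z^j-Z^{j+1}=\db H^j$ and $\tau(Z^j)\leq M$. We claim that
\begin{equation}\label{eq:count}
 |Z^j|_{\lambda_j}\leq12\lambda_j^kM,\qquad
 |H^j|_{\lambda_{j+1}}\leq12\lambda_{j+1}^kM .
\end{equation}
The first inequality holds for $j=0$. Assume it for $j$. Treating the
coefficients of dimension $k$ separately and using $\lambda_{j+1}\geq4\lambda_j$
for the others, we find
\[
 \lambda_{j+1}^{-k}|Z^j|_{\lambda_{j+1}}
 \leq\tau(Z^j)+\tfrac14\lambda_j^{-k}|Z^j|_{\lambda_j}\leq4M .
\]
Lemma~\ref{lem:refine}(ii) now gives the second inequality for $j$ and the first
for $j+1$.

Put $\varepsilon_j:=s_j\log^k(1+2N_j)$. Since $N(K,s)\geq N_j$ for
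$s\in[s_{j+1},s_j]$, we have $\sum_j\varepsilon_j\leq\frac43\Ent_k(K)$. By
\eqref{eq:count} and Lemma~\ref{lem:refine}(iii), the currents
$S_j:=(-1)^{k+1}\sigma(\kappa(H^j))\in\I_{k+1}(X)$ satisfy
\[
 \M(S_j)\leq A(4s_j)^{k+1}\cdot12\lambda_{j+1}^kM
 =192\cdot32^kA\,\varepsilon_{j+1}M .
\]
As $\kappa(Z^0)=0$, we have
$\partial(S_0+\dots+S_{n-1})=(-1)^k\sigma(\kappa(Z^n))$. These cycles converge
weakly to $T$ by Lemma~\ref{lem:approx}, because
$s_n^{k+1}|Z^n|_{\lambda_n}\lesssim\varepsilon_nM\to0$. Hence
$\Fill(T)\leq\sum\M(S_j)\leq256\cdot32^kA\,\Ent_k(K)M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Let $T\in\I_k(X)$ be a cycle of mass $M>0$, and put $\rho:=\frac14M^{1/k}$. We
first find $S\in\I_{k+1}(X)$ and finitely many cycles $U_i$ with
\begin{equation}\label{eq:onestep}
 T=\partial S+\sum_iU_i,\qquad\M(S)\lesssim M^{\frac{k+1}k},\qquad
 \sum_i\M(U_i)^{\frac{k+1}k}\leq\tfrac12M^{\frac{k+1}k}.
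\end{equation}

Call a cycle $U$ \emph{removable} from $F$ if $\M(U)\leq\rho^k$ and
$\M(F-U)+\frac12\M(U)<\M(F)$. Put $T_0:=T$. As long as some cycle is removable
from $T_{i-1}$, choose one, $U_i$, whose mass is at least half the supremum of the
masses of all such cycles, and put $T_i:=T_{i-1}-U_i$. Then $\sum\M(U_i)\leq2M$. So
the sequence $(T_i)$ ends at, or converges in mass to, an integral cycle $T'$ with
$\M(T')\leq M$.

No cycle is removable from $T'$. This is clear if the sequence ends. Otherwise
such a cycle $U$ would be nonzero and removable from $T_i$ for all large $i$,
which contradicts $\M(U_i)\to0$. After merging a tail of the sequence $(U_i)$ into
one cycle, we may assume that there are finitely many $U_i$, each of mass at most
$\rho^k$, and of total mass at most $2M$. This gives the last inequality in
\eqref{eq:onestep}.

By Lemma~\ref{lem:density}, $\spt T'$ is compact and is covered by $n\lesssim1$
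balls of radius $\rho$. Call two of its points equivalent if they are joined by a
finite sequence in $\spt T'$ with steps at most $2\rho$. There are at most $n$
classes $K_l$, at mutual distance at least $2\rho$. So each $K_l$ is compact and
each $T'\rstr K_l$ is an integral cycle with support $K_l$. A shortest joining
sequence meets each of the $n$ balls at most twice, so $\diam K_l\leq4n\rho$. Now
\eqref{eq:cover} gives
\[
 \Ent_k(K_l)\leq\int_0^{4n\rho}
 \log^k\Bigl(1+\frac{2\cdot8^k}{c}\max\{1,\rho/s\}^k\Bigr)ds\lesssim\rho .
\]
By \eqref{eq:entropy}, $\Fill(T')\lesssim\rho M$. This proves \eqref{eq:onestep}.

Apply \eqref{eq:onestep} to each $U_i$ and iterate. After $q$ rounds we have
$T=\partial(S_1+\dots+S_q)+F_q$, where $\M(S_q)\lesssim2^{-q}M^{(k+1)/k}$ and $F_q$
is a finite sum of cycles $U$ with
$\sum\M(U)^{(k+1)/k}\leq2^{-q}M^{(k+1)/k}$. Filling these cycles in $Y$ shows that
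$F_q\to0$ weakly. Hence $\Fill(T)\leq\sum\M(S_q)\lesssim M^{(k+1)/k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and its corollaries]
Assume (i). Proposition~\ref{prop:entropy} gives entropy inequalities for
$\I_1(X),\dots,\I_k(X)$, and Theorem~\ref{thm:step} gives the euclidean
inequalities by induction on the dimension. By \cite{BDP}, an integral $1$-current
is a countable sum of currents induced by simple Lipschitz arcs and loops, with
mass and boundary mass both additive. For $\sigma(x,y)$ with $x\neq y$ there is
exactly one arc. It joins $x$ to $y$ and has length at most $A\,d(x,y)$, so $X$ is
quasiconvex.

The converse is Proposition~\ref{prop:converse}. Corollaries~\ref{cor:LC}
and~\ref{cor:stable} now follow from Propositions~\ref{prop:LC}
and~\ref{prop:stable}.
\end{proof}

\section{The logarithmic cone-type inequality and its optimality}\label{sec:log}

\subsection{The upper bound}

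\begin{proof}[Proof of Theorem~\ref{thm:log}(a)]
Let $M:=\M(T)>0$. By Theorem~\ref{thm:main} there is $D=D(k,A)>0$ such that every
$k$-cycle $U$ has a filling of mass at most $D\,\M(U)^{(k+1)/k}$. Put
\[
 \Lambda:=\log(e+R^{-k}M),\qquad\rho:=R/\Lambda,\qquad\ell:=5D\rho .
\]
Note that $\log^+(M/\rho^k)\leq(k+1)\Lambda$. The group $\I_{k+1}(X)$ is complete
for the metric given by $\mathbf n(V):=\M(\partial V)+\M(V)/\ell$. Apply Ekeland's
principle to $\Phi(S):=\M(T-\partial S)+\M(S)/\ell$, starting at $0$. We obtain $S$
with $\Phi(S)\leq M$ and
\begin{equation}\label{eq:ekeland}
 \Phi(S)\leq\Phi(S+V)+\tfrac14\mathbf n(V)\qquad\text{for all }V\in\I_{k+1}(X).
\end{equation}
Put $T':=T-\partial S$. A cycle $U$ with $\M(U)\leq\rho^k$ has a filling $V$ with
$\M(V)/\ell\leq\M(U)/5$. Inserting it in \eqref{eq:ekeland} shows that $T'$
satisfies \eqref{eq:quasimin}.

To locate $T'$, put $u:=d(\cdot,\spt T)$ and
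$g(r):=(\|T'\|+\ell^{-1}\|S\|)(\{u>r\})$. For almost every $r>0$ the current
$V:=-S\rstr\{u>r\}$ is integral, with
$\partial V=T'\rstr\{u>r\}+\langle S,u,r\rangle$. So \eqref{eq:ekeland} gives
\[
 3g(r)\leq5\M(\langle S,u,r\rangle)\leq-5\ell g'(r).
\]
Since $g$ is non-increasing, $g(r)\leq Me^{-r/(2\ell)}$. If $x\in\spt T'$ and
$u(x)>r+\rho$, then $g(r)\geq c\rho^k$ by Lemma~\ref{lem:density}. Therefore
$u\lesssim\rho\Lambda=R$ on $\spt T'$, and $\diam(\spt T')\lesssim R$.

If $T'\neq0$, then \eqref{eq:cover} gives
$\log(1+2N(\spt T',s))\lesssim\Lambda+\log^+(\rho/s)$, and hence
$\Ent_k(\spt T')\lesssim R\Lambda^k$. By Proposition~\ref{prop:entropy},
$\Fill(T)\leq\ell M+\Fill(T')\lesssim RM\Lambda^k$.
\end{proof}

\subsection{The example}

Let $L\geq8$ and let $(V,d_V)$ be a finite metric space of diameter at most $L$.
Let $\Delta(V)\subset\ell^1(V)$ be the simplex of probability vectors. For
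$p\in\Delta(V)$ and $v\in V$ put
\[
 b_p(v):=\sum_{v'}d_V(v,v')p_{v'},\qquad w(p):=\sum_vp_vb_p(v)\in[0,L].
\]
The building block of the example is the compact space
\begin{gather*}
 X_V:=\{(s,p)\in[1,L]\times\Delta(V):w(p)\leq s\},\\
 d\bigl((s,p),(t,q)\bigr):=\|sp-tq\|_1+\|b_p-b_q\|_\infty .
\end{gather*}
We view it as a subset of the normed space $\ell^1(V)\oplus_1\ell^\infty(V)$. Two
points $(s,p)$, $(t,q)$ of $[1,L]\times\Delta(V)$, with $d$ given by the same
formula, satisfy
\begin{equation}\label{eq:block}
 |s-t|\leq d,\qquad s\|p-q\|_1\leq2d,\qquad|w(p)-w(q)|\leq2\|b_p-b_q\|_\infty .
\end{equation}
The last inequality follows from
$w(p)-w(q)=\sum_v(p_v+q_v)(b_p(v)-b_q(v))$.

\begin{lem}\label{lem:blockLC}
For every $m$, the space $X_V$ is Lipschitz $m$-connected with a constant
depending only on $m$.
\end{lem}

\begin{proof}
Let $f\colon S^m\to X_V$ be $\delta$-Lipschitz, and put $r(y):=1-|y|$. Take a
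smooth Whitney partition of unity $(\varphi_i)$ on the open unit ball and points
$y_i\in S^m$ such that $|y-y_i|\leq Cr(y)$ on $\spt\varphi_i$ and
$\sum|\nabla\varphi_i|\leq C/r$, where $C=C(m)$. Write $f(y_i)=(s^i,p^i)$ and
define $\bar f=(\bar s,\bar p)$ by
\[
 \bar p:=\sum\varphi_ip^i,\qquad
 \bar s:=\min\Bigl\{L,\ \sum\varphi_is^i+6C\delta r\Bigr\}.
\]
Fix $y$, an index $l$ with $y\in\spt\varphi_l$, and $\eta:=2C\delta r(y)$. If
$y\in\spt\varphi_i$, then $d(f(y_i),f(y_l))\leq\eta$. Since $b_p$ is affine in $p$,
\eqref{eq:block} gives $w(\bar p)\leq s^l+2\eta\leq\sum\varphi_is^i+3\eta$ at $y$.
Thus $\bar f(y)\in X_V$. Moreover $|\bar s-s^l|\leq4\eta$ and
$d(\bar f(y),f(y_l))\leq7\eta$, so $\bar f$ extends $f$ continuously.

Because $\sum\nabla\varphi_i=0$, the derivatives of $\bar s$ and of $b_{\bar p}$ in
a unit direction have norm $\lesssim\delta$ almost everywhere. The derivative
$\bar p'$ in such a direction satisfies
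\[
 \bar s\,\|\bar p'\|_1\leq(s^l+4\eta)\,\frac Cr\,\min\{2,2\eta/s^l\}
 \leq\frac{10C\eta}{r}=20C^2\delta .
\]
Hence $\bar f$ is Lipschitz with constant $C'(m)\delta$.
\end{proof}

Now let $Q$ be a closed connected oriented hyperbolic $k$-manifold, $k\geq2$, with
injectivity radius $2L\geq16$. Fix a smooth triangulation whose simplices have
diameter at most $1$. Let $\nu$ be the number of its $k$-simplices, and let $V$ be
its vertex set with $d_V:=\min\{d_Q,L\}$.

\begin{lem}\label{lem:lower}
There is a cycle $T\in\I_k(X_V)$ with $\diam(\spt T)=L+2$ and
\[
 \vol(Q)\lesssim\M(T)\lesssim\nu,\qquad L^{k+1}\vol(Q)\lesssim\Fill(T),
\]
where the implicit constants depend only on $k$.
\end{lem}

\begin{proof}
The set $\mathcal R:=\{p\in\Delta(V):\diam(\spt p)<L\}$ is a union of faces of
$\Delta(V)$. Let $T_0\in\I_k(\ell^1(V))$ be the fundamental cycle of the
triangulation, realized by affine simplices in $\mathcal R$. On $\spt T_0$ we have
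$w\leq1$, so $\iota(p):=(1,p)$ is a Lipschitz map from $\spt T_0$ to $X_V$. It is
$2$-Lipschitz on each simplex. The cycle $T:=\iota_\#T_0$ thus has mass
$\lesssim\nu$. Its support has diameter $L+2$, since $V$ contains two points at
distance $L$.

\emph{A closed form on $\mathcal R$.} A subset of $Q$ of diameter less than $L$
lifts isometrically to $\mathbb H^k$, uniquely up to a deck transformation. If
$\{v_0,\dots,v_k\}\subset V$ is such a set, let $\gamma(v_0,\dots,v_k)$ be the
signed volume of the geodesic simplex spanned by the lift. Otherwise put
$\gamma(v_0,\dots,v_k):=0$. Then $\gamma$ is alternating and satisfies the cocycle
identity on every set of diameter less than $L$. As $k\geq2$, the volumes of
geodesic simplices in $\mathbb H^k$ are bounded, so $|\gamma|\lesssim1$. Consider
the form
\[
 \Omega:=\sum_{v_0,\dots,v_k}\gamma(v_0,\dots,v_k)\,p_{v_0}\,
 dp_{v_1}\wedge\dots\wedge dp_{v_k}
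\]
on $\ell^1(V)$. Compactly supported integral currents in this finite dimensional
space are classical ones \cite[Theorem 11.1]{AK}, so they act on $\Omega$. We need
three properties.

First, $(\partial G)(\Omega)=0$ for every $G\in\I_{k+1}(\ell^1(V))$ supported in
$\mathcal R$. Indeed,
\[
 d\Omega(\xi_0,\dots,\xi_k)=(k+1)!\sum\gamma(v_0,\dots,v_k)\,
 \xi_0(v_0)\cdots\xi_k(v_k).
\]
On a face of $\mathcal R$ with a vertex $v$, the cocycle identity writes
$\gamma(v_0,\dots,v_k)$ as
$\sum_i(-1)^i\gamma(v,v_0,\dots,\widehat{v_i},\dots,v_k)$, and vectors tangent to
the face have coordinate sum $0$. So $d\Omega$ vanishes on every face. Almost
every approximate tangent plane of $G$ is tangent to a face, and the claim
follows.

Second, $|F(\Omega)|\lesssim\M(F)$ for every $F\in\I_k(\ell^1(V))$ supported in
$\mathcal R$. Indeed, $|\Omega_p(\xi_1,\dots,\xi_k)|\lesssim\prod\|\xi_i\|_1$ for
$p\in\Delta(V)$. By \cite[Theorem 9.5]{AK}, mass is computed from the volume on
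tangent planes for which a smallest parallelepiped containing the unit ball has
volume $2^k$. An Auerbach basis of a tangent plane consists of unit vectors and
spans a parallelepiped of volume at least $1$. This gives the bound, independently
of $V$.

Third, $T_0(\Omega)=\vol(Q)$. The integral of $\Omega$ over an oriented face
$[v_0,\dots,v_k]$ is $\gamma(v_0,\dots,v_k)$. So $T_0(\Omega)$ is the integral of
the volume form over the straightened fundamental cycle of $Q$, and straightening
preserves the homology class \cite{Gr82}.

\emph{A contracting map to $\mathcal R$.} For $(s,p)\in X_V$ with $s\leq L/4$ put
\[
 \hat p_v:=p_v\max\{0,1-2b_p(v)/L\},\qquad\Psi(s,p):=\hat p/\|\hat p\|_1 .
\]
Here $\|\hat p\|_1\geq1-2w(p)/L\geq\frac12$. If $\hat p_v$ and $\hat p_{v'}$ are
positive, then $d_V(v,v')\leq b_p(v)+b_p(v')<L$. So $\Psi$ takes values in
$\mathcal R$. For two points $(s,p)$, $(t,q)$ of its domain at distance $d$,
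\eqref{eq:block} gives
\[
 \|\Psi(s,p)-\Psi(t,q)\|_1\leq4\|\hat p-\hat q\|_1
 \leq4\Bigl(\|p-q\|_1+\frac2L\|b_p-b_q\|_\infty\Bigr)\leq\frac{12d}{s}.
\]
Since $\spt\hat p\subset\spt p$, the straight homotopy from $\Psi\circ\iota$ to
the identity of $\spt T_0$ stays in $\mathcal R$. Hence
$(\Psi_\#T)(\Omega)=\vol(Q)$, and in particular $\vol(Q)\lesssim\M(T)$.

Let $S\in\I_{k+1}(X_V)$ be a filling of $T$. For almost every $t\in(1,L/4)$ the
current $S\rstr\{s\leq t\}$ is integral, with boundary $T+S_t$, where the slice
$S_t:=\langle S,s,t\rangle$ is supported in $\{s=t\}$. On this set $\Psi$ is
$(12/t)$-Lipschitz. Therefore
\[
 \vol(Q)=|(\Psi_\#S_t)(\Omega)|\lesssim t^{-k}\M(S_t).
\]
Multiplying by $t^k$ and integrating over $(1,L/4)$ gives
$L^{k+1}\vol(Q)\lesssim\M(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}(b)]
Fix $k\geq2$. There are a closed oriented hyperbolic $k$-manifold, a number
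$\theta>0$, and finite connected covers $Q_n$ with $\vol(Q_n)\to\infty$ and
$\inj(Q_n)\geq\theta\log\vol(Q_n)$. One may take congruence covers of an
arithmetic manifold, see \cite[3.C.6]{Gr96} and \cite{Mu}. We may assume
$L_n:=\frac12\inj(Q_n)\geq8$. Lift a fixed fine triangulation of the base to
$Q_n$, and let $T_n$ be the cycle of Lemma~\ref{lem:lower}.

Up to factors independent of $n$, the mass of $T_n$ equals $\vol(Q_n)$, and
$R_n=L_n+2$. Since $Q_n$ contains an embedded hyperbolic ball of radius $L_n$, we
have $R_n^{-k}\M(T_n)\to\infty$. On the other hand,
$\log(e+R_n^{-k}\M(T_n))$ is at most a constant multiple of $L_n$. So
Lemma~\ref{lem:lower} gives the asserted lower bound inside the block containing
$T_n$.

This bound and the constants in Lemma~\ref{lem:blockLC} are invariant under
scaling. Enumerate the blocks for all $k$ and $n$ as $X_1,X_2,\dots$, rescale $X_i$
to have diameter $1/i$, and give $X:=\prod X_i$ the supremum metric. Then $X$ is
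compact. It is Lipschitz $m$-connected for every $m$, because maps can be extended
coordinatewise with uniform constants. Each $X_i$ is isometric to a $1$-Lipschitz
retract of $X$, so its cycles have the same filling volume in $X$ as in $X_i$.
\end{proof}

\end{document}
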